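# Regularity and Efficiency beyond First Order, with Optimal Tests for Many Mediation Pathways

Claude

*Autonomous unpublished manuscript*

**Abstract.** Inference on mediation effects is non-regular because a product of coefficients has zero gradient at the origin. In fixed dimension, classical theory determines which functionals can be estimated regularly and how well. We answer both questions for arbitrary functionals of any number of local parameters, without assuming that a linear term dominates. Every such problem has a Gaussian limit experiment, whose coordinates are asymptotically normal polynomials of all degrees. Some estimator has a consistently estimable sampling law exactly when the functional is a linear function of these coordinates with a finite information bound. In that case we prove a convolution theorem, a minimax bound and a power envelope, all with sharp constants. For path effects in a network of any size, either the product-of-coefficients estimator is asymptotically normal and efficient, or no estimator with the same rate can be calibrated. With a diverging number of mediators, a corrected Sobel test has asymptotically uniform $p$-values over the whole composite null and attains the envelope. The estimation theory extends to non-Gaussian models with independent blocks.

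*Keywords:* Mediation analysis; Composite hypothesis; Convolution theorem; Limit experiment; Wiener chaos.

## 1. Introduction

In a linear structural equation model, the effect of an exposure that passes through $J$ mediators is an inner product $\alpha^\top\beta$. Its gradient vanishes at $\alpha=\beta=0$, where the test of Sobel (1982) and the ordinary bootstrap are conservative. He, Song and Xu (2024) studied this point by perturbing each coefficient by a multiple of $n^{-1/2}$. Their adaptive bootstrap takes the perturbations as inputs and sets them to zero for testing. They keep $J$ fixed and leave many mediators open. For one mediator, Miles and Chambaz (2021) obtained minimax optimal tests.

Two questions underlie this literature. For which effects can any method estimate the sampling law of an estimator without knowing the local parameters? When it can, what precision and power are possible?

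In fixed dimension the answers are classical. Regular estimation requires local linearity (van der Vaart, 1991), and Hájek (1970) then gives the best limit law. Regularity fails at kinks (Hirano and Porter, 2012) and at zero gradients (Bei and Navjeevan, 2026).

These answers change with many parameters. If $a_j,b_j$ are observed with standard normal errors, then $J^{-1/2}\sum_j a_jb_j$ has zero gradient at the origin, yet its plug-in estimator is asymptotically normal as $J\to\infty$. Existing theory covers parts of this regime. Koltchinskii and Zhilova (2021) prove efficiency when the linear term dominates. Higher-order influence functions give optimal rates (Robins et al., 2008). Sharp bounds are known for particular structures, such as incidental parameters (Strasser, 1996) and invariant procedures with many instruments (Chioda and Jansson, 2009). Lahiry, Mukherjee and Sur (2026) prove asymptotic normality with proportionally many mediators and non-vanishing signals. We know of no characterization of regularity, and no convolution theorem, for general functionals whose higher-order terms matter.

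This paper supplies both. We assume no smoothness of the functional and no bound on the dimension. Differentiability is replaced by a condition on a Hermite expansion: terms of every order are allowed, provided their coefficient tensors have vanishing operator norms. The Cramér–Rao bound is replaced by the full series of Bhattacharyya (1946), and the best limit law is always normal.

One ingredient is borrowed. Gaussian polynomials of bounded degree are approximately polynomials in asymptotically normal ones; see De and Servedio (2014), Herry, Malicet and Poly (2024), Assaad (2026) and Jones (2026). Lemma 2 follows Jones's ultraproduct proof. De, Mossel and Neeman (2018) combined such decompositions with noise smoothing for non-interactive simulation. Our contribution is the statistical theory, and in particular the proof that regularity forces linearity in the new coordinates.

Section 2 sets up the model and Section 3 gives the general theory. Section 4 treats mediation pathways, Section 5 removes normality, and Section 6 discusses the scope. Proofs are in the Supplementary Material.

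*Notation.* We write $\Phi$ for the standard normal distribution function and $z_\omega=\Phi^{-1}(1-\omega)$. For a tensor $A$, $\|A\|$ is the Euclidean norm of its entries. Its operator norm $\|A\|_{\rm op}$ is the largest spectral norm among the matrices formed by splitting its indices into two non-empty groups. We set $\|A\|_{\rm op}=0$ for tensors of order one.

## 2. Local Model and Regular Estimation

*Mediation analysis model.* With exposure $S$, covariates $X$, mediators $M\in\mathbb R^J$ and outcome $Y$, consider
$$M=\alpha S+\Gamma X+\epsilon_M,\qquad Y=\beta^\top M+\tau_SS+\gamma^\top X+\epsilon_Y. \tag{1}$$
Under the usual identification assumptions, the joint mediation effect is $\alpha^\top\beta$. Measuring coefficients in units of their standard errors leads to the canonical model
$$D\sim N(\theta,I_d). \tag{2}$$
Here $d=d_n$ is arbitrary. The target $f_n(\theta)$ is any measurable real function, with its normalizing rate included. Corollary 5 returns to model (1) with unknown covariances.

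*Local neighbourhoods.* Around an arbitrary centre $\mu=\mu_n$, write
$$\theta_i=\mu_i+\lambda_i^{1/2}\xi_i,\qquad i=1,\dots,d. \tag{3}$$

**Condition 1.** The vector $\xi$ is standard normal, and $0\le\lambda_i=\lambda_{n,i}\le\bar\lambda$ for a constant $\bar\lambda>0$.

The law of $\xi$ gives meaning to "almost all local parameters". We write $\mathrm E_\theta$ for expectation at a fixed parameter. The symbols $\mathrm P$, $\mathrm E$, $o_P$ and the word "tight" refer to the joint law of $(\theta,D)$. Statistics may be randomized and may depend on $\mu$ and $\lambda$.

*Regularity.* Let $G_{n,\theta}$ be the law of $T_n-f_n(\theta)$ under $\theta$, and let $d_{BL}$ be the bounded Lipschitz distance.

- $T_n$ is *regular with limit* $G$ if $d_{BL}(G_{n,\theta},G)=o_P(1)$.
- $T_n$ is *calibrable* if $T_n-f_n(\theta)$ is tight and some data-dependent law $\hat G_n$ satisfies $d_{BL}(G_{n,\theta},\hat G_n)=o_P(1)$.

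The law $\hat G_n$ may come from any bootstrap, pre-test or analytic approximation. In fixed dimension, Hájek's regularity implies ours. Requiring convergence only for almost all parameters strengthens the necessary conditions and lower bounds below.

## 3. Asymptotic Theory

*Higher-order scores.* Put
$$W_i=\frac{D_i-\mu_i}{(1+\lambda_i)^{1/2}},\qquad \rho_i=\Big(\frac{\lambda_i}{1+\lambda_i}\Big)^{1/2}\le\bar\rho=\Big(\frac{\bar\lambda}{1+\bar\lambda}\Big)^{1/2}.$$
Then $\xi_i$ and $W_i$ are standard normal with correlation $\rho_i$. For a symmetric tensor $A$ of order $j$, let $I_j(A;x)$ be $\sum A_{i_1\cdots i_j}x_{i_1}\cdots x_{i_j}$ with each power $x_i^m$ replaced by the monic Hermite polynomial of degree $m$.

An *$\varepsilon$-polynomial* has degree at most $1/\varepsilon$ and involves only coordinates with $\rho_i\ge\varepsilon$. A sequence of polynomials is *admissible* if it is bounded in $L^2$ and consists of $\varepsilon$-polynomials for one $\varepsilon>0$. A bounded sequence of tensors is *diffuse* if $\|A_n\|_{\rm op}\to0$. A *score* is an admissible sequence $h_n=\sum_{j\ge1}I_j(A_{n,j};\cdot)$ whose tensors are diffuse.

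In fixed dimension every score is asymptotically linear. In growing dimension, $J^{-1/2}\sum_{j\le J}x_jx_{J+j}$ is also a score when the $\lambda_i$ stay away from zero. The first theorem shows that scores carry all the information.

**Theorem 1 (Limit experiment).** *Assume Condition 1, and let $f_n(\theta)$ and the statistics $T_n$ be tight. Every subsequence has a further subsequence, with at most countably many scores $h^1,h^2,\dots$, along which*
$$\big(f_n(\theta),\{h^l_n(\xi)\}_l,\{h^l_n(W)\}_l,T_n\big)\xrightarrow{d}(F,\eta,\zeta,T),$$
*and the following hold.*

*(i) $\zeta=\mathsf R\eta+(I-\mathsf R^2)^{1/2}Z$, where $\eta$ and $Z$ are independent standard normal sequences and $\mathsf R$ is self-adjoint with $0\le\mathsf R\le\bar\rho I$.*

*(ii) $F,\eta,\zeta,T$ form a Markov chain. Jointly with the above, $\mathrm E_\theta g(T_n)\xrightarrow{d}\mathrm E\{g(T)\mid\eta\}$ for each bounded continuous $g$.*

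*(iii) If $f_n(\theta)$ is an admissible polynomial in $\xi$ of degree at most $k$, then $F$ is an $L^2$ limit of polynomials in $\eta$ of degree at most $k$.*

Tightness is no real restriction. If any estimator has tight errors, then $f_n(\theta)$ is tight after centring; see the proof of Theorem 2.

*Diffuse differentiability.* We call $f_n$ *diffusely differentiable with bound* $V<\infty$ if there are statistics
$$T_n^\circ=c_n+\sum_{j\ge1}I_j(B_{n,j};W)$$
with bounded variances such that:

- (D1) $f_n(\theta)=\mathrm E_\theta T^\circ_n+o_P(1)$;
- (D2) $B_{n,j}$ is diffuse for each $j$;
- (D3) the $L^2$ distance from $T_n^\circ$ to the $\varepsilon$-polynomials in $W$ has a limit superior that tends to zero with $\varepsilon$;
- (D4) $\mathrm E\,\mathrm{Var}_\theta(T^\circ_n)\to V$.

With $\tilde f_n(\theta)=\mathrm E_\theta T_n^\circ$, Hermite expansion at $\theta$ gives the Bhattacharyya series
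$$V=\lim_n\ \mathrm E\sum_{j\ge1}\frac{\|\nabla^j\tilde f_n(\theta)\|^2}{j!}.$$

**Theorem 2 (Characterization of regularity).** *Under Condition 1, consider the statements:*

*(i) $f_n$ is diffusely differentiable;*

*(ii) $f_n$ has a regular estimator;*

*(iii) $f_n$ has a calibrable estimator.*

*Then (i) implies (ii), and (ii) implies (iii). If (iii) holds, every subsequence has a further subsequence along which (i) holds.*

**Theorem 3 (Efficiency).** *Assume Condition 1, and let $f_n$ be diffusely differentiable with bound $V$.*

*(i) $T_n^\circ$ is regular with limit $N(0,V)$. If $T_n$ is regular with limit $G$, then $T_n-T_n^\circ$ converges in law to some $K$, and*
$$G=N(0,V)*K.$$

*(ii) Let $\ell(x)$ be a bounded, continuous, non-decreasing function of $|x|$. For any estimators $T_n$ and any sets with $\mathrm P(\theta\in\Theta_n)\to1$,*
$$\liminf_n\ \sup_{\theta\in\Theta_n}\mathrm E_\theta\,\ell\{T_n-f_n(\theta)\}\ge\int\ell\,dN(0,V).$$

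*(iii) If $V>0$, tests $\phi_n$ of $H_0:f_n(\theta)\le0$ with asymptotic size at most $\omega$ satisfy*
$$\mathrm E_\theta\phi_n\le\Phi\{V^{-1/2}|f_n(\theta)|-z_\omega\}+o_P(1).$$
*Rejecting when $T_n^\circ>V^{1/2}z_\omega$ has rejection probability $\Phi\{V^{-1/2}f_n(\theta)-z_\omega\}+o_P(1)$.*

**Remark 1.** In fixed dimension, (D2) removes all terms of order two or more, and we recover the theorems of van der Vaart and Hájek for model (2). In particular, for fixed $J$ no bootstrap for $\alpha^\top\beta$ is consistent throughout a local neighbourhood of the origin.

**Remark 2.** The theory covers non-polynomial targets. Let $\mu=0$, $\lambda_i\equiv\lambda>0$ and $f_n=J^{-1/2}\sum_jg(a_j,b_j)$, with $g$ square integrable and $J\to\infty$. Let $g_l$ be the degree-$l$ Hermite component of $g$ under (3). A regular estimator exists exactly when
$$V=\sum_{l\ge1}\{(1+1/\lambda)^l-1\}\,\mathrm Eg_l^2<\infty.$$
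This forces $g$ to agree almost everywhere with an analytic function. It holds for $a^2b^2$ and fails for $|ab|$.

## 4. Optimal Tests for Mediation Pathways

*Path effects.* On a known directed acyclic graph, a path effect is a sum of products of edge coefficients. Each product uses at most one edge into each node. Suppose that the coefficient vectors of different nodes have independent normal estimates with known covariances. Whitening them gives model (2) with a *multi-affine* $f_n$, that is, one that is affine in each coordinate.

Let $f_n$ be non-constant and multi-affine, of degree at most a fixed $k$. The product-of-coefficients estimator $f_n(D)$ is unbiased. Define
$$s_j^2(\theta)=\frac{\|\nabla^jf_n(\theta)\|^2}{j!},\qquad v(\theta)=\mathrm{Var}_\theta f_n(D)=\sum_{j=1}^ks_j^2(\theta),\qquad \kappa(\theta)=\frac{\max_{j}\|\nabla^jf_n(\theta)\|_{\rm op}}{v(\theta)^{1/2}}.$$
To test $H_0:f_n(\theta)=c$, where $c$ may depend on $n$, put
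$$\hat v=\sum_{j=1}^k(-1)^{j-1}s_j^2(D),\qquad Z(c)=\frac{f_n(D)-c}{\hat v^{1/2}},\qquad \delta(\theta)=\frac{f_n(\theta)-c}{v(\theta)^{1/2}},$$
with $Z(c)=0$ if $\hat v\le0$. Sobel's variance is the first term of $\hat v$. For a single product, $\hat v$ is the unbiased estimator of Goodman (1960).

**Theorem 4 (Dichotomy for path effects).** *Assume Condition 1 with the $\lambda_i$ bounded away from zero, and let $r_n^2=\mathrm Ev(\theta)$.*

*(i) The following are equivalent:*

- *(a) $\kappa(\mu)\to0$;*
- *(b) $\{f_n(D)-f_n(\mu)\}/v(\mu)^{1/2}\xrightarrow{d}N(0,1)$ under $\theta=\mu$;*
- *(c) $f_n/r_n$ has a calibrable estimator.*

*In that case $\kappa(\theta)=o_P(1)$, and $f_n/r_n$ is diffusely differentiable with $T_n^\circ=f_n(D)/r_n$ and $V=1$.*

*(ii) Along any parameters $\theta_n$ with $\kappa(\theta_n)\to0$, we have $\hat v/v(\theta_n)\to1$ in probability and $Z\{f_n(\theta_n)\}\xrightarrow{d}N(0,1)$. Sobel's variance is asymptotic to $\sum_jj\,s_j^2(\theta_n)$. The parametric bootstrap law is asymptotically normal with variance $\sum_j(2^j-1)s_j^2(\theta_n)$.*

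*(iii) Suppose $\kappa(\mu)\to0$. Let $\phi_n$ have asymptotic size at most $\omega$ on $\{f_n=c,\ \kappa\le\varepsilon_n\}$ for every $\varepsilon_n\to0$, as any uniformly valid test does. Then*
$$\mathrm E_\theta\phi_n\le\Phi(|\delta|-z_\omega)+o_P(1). \tag{4}$$
*If also $\mathrm E_\theta\phi_n\ge\omega-o_P(1)$, then*
$$\mathrm E_\theta\phi_n\le\Phi(\delta-z_{\omega/2})+\Phi(-\delta-z_{\omega/2})+o_P(1). \tag{5}$$
*The one-sided tests based on $Z(c)$ attain (4) on their respective sides, and the two-sided test attains (5).*

*Many mediators with unknown covariance.* Take $n$ observations from (1), with a fixed design $(S,X)$ of full rank $p$. Let $\epsilon_M\sim N(0,\Sigma)$ and $\epsilon_Y\sim N(0,\sigma^2)$ be independent, with $\Sigma$ positive definite. Put $m=n-p$, and let $q$ be the residual sum of squares of $S$ on $X$. Using least squares estimates and unbiased residual covariances, define
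$$Z(c)=\frac{\hat\alpha^\top\hat\beta-c}{\{\hat\beta^\top\hat\Sigma\hat\beta/q+\hat\sigma^2\hat\alpha^\top\hat\Sigma^{-1}\hat\alpha/m-J\hat\sigma^2/(qm)\}^{1/2}},$$
again set to zero if the variance estimate is not positive. The standardized parameters are
$$a=q^{1/2}\Sigma^{-1/2}\alpha,\qquad b=\frac{m^{1/2}\Sigma^{1/2}\beta}{\sigma},\qquad \delta=\frac{(qm)^{1/2}(\alpha^\top\beta-c)}{\sigma(|a|^2+|b|^2+J)^{1/2}}.$$

**Corollary 5 (Joint mediation effect).** *Suppose $J\to\infty$ and $(J+p)/n\to0$.*

*(i) For each $x$, $\Pr\{Z(c)\le x\}-\Phi(x-\delta)\to0$ uniformly over $c$ and all parameters. Hence $2\Phi(-|Z(0)|)$ is asymptotically uniform, uniformly over the null $\alpha^\top\beta=0$.*

*(ii) Fix any sequence of $(\Sigma,\sigma)$, and let $(a,b)$ follow (3) as in Theorem 4. For every test of asymptotic size at most $\omega$, the infimum of its power over $(\tau_S,\Gamma,\gamma)$ obeys (4). It obeys (5) if the test is asymptotically unbiased. The tests based on $Z(c)$ attain these bounds.*

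**Remark 3.** When $|a|^2+|b|^2=o(J)$, Sobel's method doubles the variance, and the parametric bootstrap of Theorem 4 triples it. At the two-sided 5% level, where the corrected test has limiting power 80%, these methods have limiting power 51% and 28%.

## 5. Extension beyond Gaussian Models

*(1) Model.* Let $(\theta_i,D_i)$, $i\le d_n$, be independent blocks in standard Borel spaces. Given $\theta_i=t$, the observation $D_i$ has law $P_{i,t}$. Its marginal law is $\bar P_i$. All these laws may depend on $n$.

**Condition 2.** (C2.1) There are constants $C$ and $\bar\rho\in(0,1)$ such that $\chi^2(P_{i,t}\|\bar P_i)\le C$ for all $i,t$, and the maximal correlation of $\theta_i$ and $D_i$ is at most $\bar\rho$. (C2.2) If $\theta^{(i)}$ is $\theta$ with block $i$ redrawn independently, then $\max_i\mathrm E\{1\wedge|f_n(\theta)-f_n(\theta^{(i)})|\}\to0$.

The first part makes the perturbations local. The second says that no single block matters.

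*(2) Scores.* Conditional expectation within block $i$ has singular values $\rho_{il}>0$ and centred orthonormal singular functions $\xi_{il}(\theta_i)$, $W_{il}(D_i)$, so that
$$\mathrm E(W_{il}\mid\theta_i)=\rho_{il}\xi_{il},\qquad \mathrm E(\xi_{il}\mid D_i)=\rho_{il}W_{il}.$$
Use the pairs $(i,l)$ as the coordinates of Section 3, with two changes. Tensors must vanish whenever two indices share a block. Diffuse tensors must also satisfy $\max_i\mathrm{Inf}_i(A_n)\to0$, where $\mathrm{Inf}_i(A)$ is the sum of squares of the entries whose first index lies in block $i$.

*(3) Asymptotic theory.*

**Theorem 6 (General block models).** *Under Condition 2, Theorem 2 and parts (i) and (ii) of Theorem 3 hold.*

For example, take densities $p_0(1+\sum_i\theta_iu_i)$ with independent uniform signs $\theta_i$. Suppose $|u_i|\le1/2$, $\int u_ip_0=0$, and the $u_i$ have disjoint supports of probability $O(1/n)$. With a Poisson sample size of mean $n+n^{2/3}$, the cells are independent blocks with bounded $\chi^2$ divergences. Each cell is empty with a probability that is free of $\theta_i$ and bounded below, so (C2.1) holds. Such a sample contains $n$ observations with probability tending to one. For functionals satisfying (C2.2), the necessary condition and the lower bounds therefore apply to $n$ i.i.d. observations from any model containing these densities.

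## 6. Discussion

A zero gradient does not by itself make an effect non-regular. For path effects, the obstruction is a higher derivative that concentrates in a few directions. When the derivatives are spread over many pathways, calibration is possible and there is a sharp optimum.

The results have three limits. First, the power bounds hold for almost all local alternatives, which allows exceptional points. Second, for a general functional the efficient estimator may depend on the neighbourhood, as in classical local theory; the procedures of Section 4 do not. Third, when $\kappa(\mu)\not\to0$, Theorem 1 identifies the limit problem, but we do not construct an optimal test for it.

## Supplementary Material

### A. Preliminaries for the Proofs

*Limits.* Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Unless stated otherwise, limits are along $\mathcal U$, including those that define scores. A limit that is the same for every $\mathcal U$ is an ordinary limit. Countably many limits in metric spaces can be realized along one subsequence, chosen inside any given member of $\mathcal U$.

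The joint laws of finitely many tight sequences converge along $\mathcal U$. Kolmogorov's theorem therefore provides one probability space carrying a limit $[u]$ of every tight sequence $u=(u_n)$. Brackets commute with continuous maps, and with expectations under uniform integrability.

Let $\mathcal G_\theta$ be generated by the limits of functions of $\theta$, and $\mathcal G_D$ by the limits of statistics. Limits of uniformly bounded sequences are dense in the corresponding $L^2$ spaces. Testing against them gives, for uniformly bounded $u_n$,
$$\mathrm E([u]\mid\mathcal G_\theta)=[\mathrm E_\theta u],\qquad \mathrm E([u]\mid\mathcal G_D)=[\mathrm E(u\mid D)]. \tag{6}$$
Conditioning on $D$ includes any auxiliary randomization.

*Smoothing.* Let $R$ multiply the entry $A_{i_1\cdots i_j}$ by $\rho_{i_1}\cdots\rho_{i_j}$. Mehler's formula gives $\mathrm E_\theta I_j(A;W)=I_j(RA;\xi)$ and $\mathrm E\{I_j(A;\xi)\mid D\}=I_j(RA;W)$. This has two consequences.

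First, $\mathrm{Var}\,\mathrm E(w\mid D)\le\bar\rho^2\,\mathrm{Var}\,w$ for every square integrable function $w$ of $\theta$. Hence every statistic $u$ satisfies
$$(1-\bar\rho^2)\,\mathrm{Var}\,w\le\mathrm E|u-w|^2. \tag{7}$$
Second, if $|u|\le1$ and $p$ is the projection of $\mathrm E_\theta u$ on the $\varepsilon$-polynomials in $\xi$, then
$$\|\mathrm E_\theta u-p\|_2\le\max(\varepsilon,\bar\rho^{1/\varepsilon}). \tag{8}$$
The same holds with the roles of $\theta$ and $D$ exchanged.

We use the product formula, the diagram formula and hypercontractivity for Gaussian polynomials (Janson, 1997, Chapters 3 and 5). The lemmas below are proved in Section E.

**Lemma 1.** *Contract tensors $A^1,\dots,A^r$, $r\ge3$, completely along a connected multigraph without loops. The result has absolute value at most $\max_l\|A^l\|_{\rm op}\prod_{l'\ne l}\|A^{l'}\|$.*

Joint cumulants of order at least three of scores evaluated at $\xi$ or $W$ are finite sums of such contractions. The factors $\rho_i$ can be absorbed without increasing any norm. These cumulants therefore vanish in the limit, so
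$$\eta(h)=[h(\xi)],\qquad\zeta(h)=[h(W)]$$
are jointly Gaussian. This is the criterion of Nualart and Peccati (2005).

Let $H$ be the completion of the scores under $\langle h,g\rangle=\lim\mathrm Eh_n(\xi)g_n(\xi)$. The map $R$ induces a self-adjoint operator with $0\le\mathsf R\le\bar\rho I$. Its range is dense, because $R^{-1}$ takes scores to scores. Both $\eta$ and $\zeta$ extend to isonormal processes on $H$, with $\mathrm E\eta(h)\zeta(g)=\langle h,\mathsf Rg\rangle$. Let $\mathcal C_k$ be the $L^2$ closure of the polynomials in $\eta$ of degree at most $k$.

**Lemma 2.** *If $p$ is admissible of degree at most $k$, then $[p(\xi)]\in\mathcal C_k$. The same holds for $[p(W)]$ and $\zeta$.*

**Lemma 3.** *For $u\in L^2(\mathcal G_D)$ and $w\in L^2(\mathcal G_\theta)$,*
$$\mathrm E(u\mid\mathcal G_\theta)=\mathrm E(u\mid\eta),\qquad \mathrm E(w\mid\mathcal G_D)=\mathrm E(w\mid\zeta).$$
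*In particular, $\mathcal G_D$ and $\eta$ are conditionally independent given $\zeta$.*

**Lemma 4.** *Let $F$ be a real random variable and $t_0>0$. Suppose that for $|t|\le t_0$ we have $e^{itF}=\mathrm E(w_t\mid\eta)$, where $w_t$ is a function of $\zeta$ with $|w_t|\le2$. Then $F=c+\eta(\mathsf R\psi)$ for some $c\in\mathbb R$ and $\psi\in H$.*

**Lemma 5.** *Let $F=c+\eta(\mathsf R\psi)$ and $V=|\psi|^2-|\mathsf R\psi|^2>0$. For values $V'$ arbitrarily close to $V$, there is a $\sigma$-field $\mathcal N\subset\sigma(\eta)$ with these properties:*

- *$F$ and $\mathcal N$ generate $\sigma(\eta)$, and $F$ is non-degenerate normal given $\mathcal N$;*
- *given $\eta$, each $\mathcal G_D$-measurable variable has the law of a randomized rule based on $\mathcal N$ and one observation from $N(F,V')$.*

### B. Proofs of Theorems 1–3

**Proof of Theorem 1.** Take $\mathcal U$ to contain the given subsequence, and put $F=[f]$, $T=[T]$. By Lemma 3, $\mathcal G_\theta,\eta,\zeta,\mathcal G_D$ form a Markov chain.

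Let $g$ range over a countable dense set of compactly supported continuous functions. The variables $\mathrm E\{g(F)\mid\eta\}$ and $\mathrm E\{g(T)\mid\zeta\}$ depend on countably many scores. Close this family under $R$, and let $H'$ be its closed span. Gram–Schmidt gives an orthonormal basis $h^1,h^2,\dots$ of $H'$ consisting of scores.

Since $H'$ is $\mathsf R$-invariant, the restrictions of $(\eta,\zeta)$ to $H'$ and to its orthogonal complement are independent. The Markov property and the identity $[\mathrm E_\theta g(T_n)]=\mathrm E\{g(T)\mid\eta\}$ therefore hold for the restriction to $H'$. Part (i) follows from the covariances, and part (iii) from Lemma 2. Pass to a subsequence realizing these countably many limits. Tightness extends (ii) to every bounded continuous $g$. ∎

**Proof of Theorem 2.** That (i) implies (ii) is part of Theorem 3(i), which is proved independently below. For (ii) implies (iii), take $\hat G_n=G$. Now assume (iii), and let $\mathcal U$ contain the given subsequence.

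*Step 1: tightness.* Applying (7) to $w=e^{itf_n}$ and $u=e^{itT_n}$ gives
$$(1-\bar\rho^2)\big(1-|\mathrm Ee^{itf_n}|^2\big)\le\mathrm E|e^{it(T_n-f_n)}-1|^2.$$
The right side tends to zero with $t$, uniformly in $n$. So the symmetrization of $f_n(\theta)$ is tight, and hence so is $f_n(\theta)$ minus its median. Subtract that median from $f_n$ and $T_n$, and put $F=[f]$, $T=[T]$.

*Step 2: linearity.* Apply (7) to $w=\int e^{itx}dG_{n,\theta}$ and $u=\int e^{itx}d\hat G_n$. Then $\mathrm{Var}\,w\to0$. By (6), $T-F$ is independent of $\mathcal G_\theta$. If $\varphi$ is its characteristic function, Lemma 3 gives
$$e^{itF}\varphi(t)=\mathrm E(e^{itT}\mid\mathcal G_\theta)=\mathrm E\{\mathrm E(e^{itT}\mid\zeta)\mid\eta\}. \tag{9}$$
Since $|\varphi|\ge1/2$ near zero, Lemma 4 yields $F=c+\eta(\mathsf R\psi)$.

*Step 3: the estimator.* Choose scores $g^m$ with $|g^m-\psi|<2^{-m}$. For each $m$, the following hold for all $n$ in a member of $\mathcal U$:

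- $\|g_n^l-g_n^m\|_2<2^{1-l}$ for all $l\le m$;
- every tensor of $g_n^m$ has operator norm below $1/m$;
- $\mathrm E\{1\wedge|f_n(\theta)-c-\mathrm E_\theta g_n^m(W)|\}<2^{-m}$.

Choose such indices $n_1<n_2<\cdots$ in the given subsequence, and set $T^\circ_{n_m}=c+g^m_{n_m}(W)$. The first property gives bounded variances and (D3), the second gives (D2), and the third gives (D1). A further subsequence gives (D4). ∎

In Remark 2, the normalized sums of the $g_l$ are orthogonal scores and eigenvectors of $\mathsf R$, with eigenvalues $(1+1/\lambda)^{-l/2}$. Step 2 requires their sum to lie in the range of $\mathsf R$, which is the stated condition. Conversely, dividing each score by its eigenvalue and summing defines $T_n^\circ$.

**Proof of Theorem 3.** Fix any $\mathcal U$. For parts (i) and (ii), we may take $c_n=0$. Projection on the $\varepsilon$-polynomials does not increase operator norms, so the projections of $T_n^\circ$ are scores. By (D3), they converge in $H$ to some $\psi$ as $\varepsilon\to0$. Hence
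$$[T^\circ]=\zeta(\psi),\qquad F=[f]=\eta(\mathsf R\psi),\qquad V=|\psi|^2-|\mathsf R\psi|^2.$$

(i) Lemma 3 gives $\mathrm E\{e^{it\zeta(\psi)}\mid\mathcal G_\theta\}=e^{itF-t^2V/2}$. Thus $[T^\circ-f]$ is $N(0,V)$ and independent of $\mathcal G_\theta$. Since $\mathcal U$ is arbitrary, (6) shows that $T_n^\circ$ is regular.

Let $T_n$ be regular, with limit characteristic function $\varphi$. For $h\in H$ and $g=\mathsf Rh$, compute $\mathrm Ee^{itT+i\eta(h)}$ by conditioning on $\mathcal G_\theta$ and, separately, on $\mathcal G_D$. This gives
$$\varphi(t)\,e^{-|t\mathsf R\psi+h|^2/2}=e^{-(|h|^2-|g|^2)/2}\,\mathrm Ee^{itT+i\zeta(g)}.$$
Rearranging,
$$\mathrm Ee^{itT+i\zeta(g)}=\varphi(t)\exp\{-t^2|\mathsf R\psi|^2/2-t\langle\psi,g\rangle-|g|^2/2\}.$$
This extends to all $g\in H$, since $\mathsf R$ has dense range. At $g=-t\psi$ it reads $\mathrm Ee^{it[T-T^\circ]}=\varphi(t)e^{t^2V/2}$. The right side does not depend on $\mathcal U$, which proves (i).

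(ii) The case $V=0$ is trivial. Otherwise choose $\mathcal U$ to realize the limit inferior, and call this value $r$. Define $T\in[-\infty,\infty]$ through $[\arctan T_n]$, and extend $\ell$ by continuity. By (6), $\mathrm E\{\ell(T-F)\mid\eta\}\le r$ almost surely.

Condition on $\mathcal N$ from Lemma 5. We obtain a rule in the model $N(F,V')$ whose risk is at most $r$ for Lebesgue-almost every $F$. Average over normal priors whose variances tend to infinity. Anderson's inequality gives $r\ge\int\ell\,dN(0,V')$. Let $V'\to V$.

(iii) The bound is trivial if $|c_n|\to\infty$ along $\mathcal U$. Otherwise $F=c+\eta(\mathsf R\psi)$. By (6) and Lemma 3, $\pi=[\mathrm E_\theta\phi]$ equals $\mathrm E([\phi]\mid\eta)$. Validity implies, with $C=0$, that
$$\pi\le\omega+C|F|\quad\text{almost surely on }\{F<0\}. \tag{10}$$
Given $\mathcal N$, the variable $\pi$ agrees almost everywhere with a power function in the model $N(F,V')$. That function is continuous, so (10) bounds it by $\omega$ at zero. The Neyman–Pearson lemma gives $\pi\le\Phi(|F|/\sqrt{V'}-z_\omega)$. Let $V'\to V$. Since $\mathcal U$ is arbitrary, the bound follows. The last assertion follows from (i). ∎

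We record two facts for later use. The argument needs only (10), with any finite $C$. If also $\pi\ge\omega$ almost surely, the conditional test is unbiased, so its power is at most that of the two-sided normal test.

### C. Proofs for Section 4

**Lemma 6.** *In the setting of Theorem 4, let $\kappa(\theta_n)\to0$. Let $\theta'\sim N\{\theta_n,\mathrm{diag}(\lambda_i')\}$ with bounded $\lambda_i'$. Then $\kappa(\theta')\to0$ and $\{s_j^2(\theta')-\mathrm Es_j^2(\theta')\}/v(\theta_n)\to0$ in probability. Moreover, for any $\theta_n$,*
$$\mathrm Es_j^2(\theta')=\sum_{|L|=j}\ \sum_{U\supseteq L}\{\partial_Uf_n(\theta_n)\}^2\prod_{i\in U\setminus L}\lambda_i', \tag{11}$$
*where $L$ and $U$ are sets of coordinates.*

**Proof of Theorem 4.** (i) By (11), $r_n^2\asymp v(\mu)$. Derivative tensors of a multi-affine function vanish on diagonals, so its Taylor expansion is also a Hermite expansion:
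$$f_n(\mu+x)=f_n(\mu)+\sum_{j=1}^kI_j\{\nabla^jf_n(\mu)/j!;\,x\}.$$
Under (a), the cumulant argument following Lemma 1 gives (b). Taking $x_i=(1+\lambda_i)^{1/2}W_i$ verifies (D1)–(D4) for $f_n(D)/r_n$ with $V=1$, which gives (c). Lemma 6 gives $\kappa(\theta)=o_P(1)$.

Assume (c). The polynomial $p_n=\{f_n(\theta)-f_n(\mu)\}/r_n$ is centred and admissible. Step 2 of the proof of Theorem 2 gives $[p]=\eta(h)$ for some $h\in H$. For every score $g$ we have $\lim\|p_n-g_n\|_2=|h-g|$, which can be made arbitrarily small. Hence the tensors of $p_n$ are diffuse. Since the $\lambda_i$ are bounded below and $\mathcal U$ is arbitrary, (a) follows.

Assume (b), and apply the construction with $\lambda_i\equiv1$. Then $[p]$ is normal, and it lies in $\mathcal C_k$ by Lemma 2. A variable $Q\in\mathcal C_j\setminus\mathcal C_{j-1}$ satisfies $\mathrm P(|Q|>t)\ge\exp(-Ct^{2/j})$ for large $t$ (Janson, 1997, Theorem 6.12). So $[p]\in\mathcal C_1$, and (a) follows as before.

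(ii) Apply Lemma 6 with $\theta'=D$. Equation (11) becomes $\mathrm E_{\theta_n}s_j^2(D)=\sum_l\binom ljs_l^2(\theta_n)$. The alternating sum over $j$ is $v(\theta_n)$, so $\hat v/v(\theta_n)\to1$ in probability. Normality follows from (i).

The term $j=1$ gives Sobel's variance. Given $D$, the bootstrap estimator has variance $v(D)$, which is the plain sum over $j$. It is asymptotically normal because $\kappa(D)\to0$ in probability.

(iii) Rescale so that $r_n=1$. By Lemma 6, $v(\theta)=1+o_P(1)$. Also, for some constant $c_0>0$, we have $|\nabla f_n(\theta)|\ge2c_0$ with probability tending to one.

Move from $\theta$ along the direction of this gradient. Directional derivatives of order at least two are bounded by operator norms, so they are $o_P(1)$. With probability tending to one, the slope therefore exceeds $c_0$ within distance one of $\theta$. If $|f_n(\theta)-c|\le c_0$, there is then a null point $\theta^0$ with $|\theta^0-\theta|\le|f_n(\theta)-c|/c_0$. At that point $v(\theta^0)\ge c_0^2$, and Taylor expansion gives $\kappa(\theta^0)=o_P(1)$.

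The total variation distance between $N(\theta,I)$ and $N(\theta^0,I)$ is at most $|\theta-\theta^0|$. The size assumption thus gives
$$\mathrm E_\theta\phi_n\le\omega+|f_n(\theta)-c|/c_0+o_P(1),$$
which is trivial when $|f_n(\theta)-c|>c_0$. This implies (10) for $f_n-c$. The proof of Theorem 3(iii) and the facts recorded after it give (4) and (5). Attainment follows from (ii) and $\kappa(\theta)=o_P(1)$. ∎

**Proof of Corollary 5.** (i) Consider any parameter sequence. Define $\hat a,\hat b$ from $\hat\alpha,\hat\beta$ using the true $\Sigma,\sigma$. The matrix $m\hat\Sigma$ is Wishart with $m$ degrees of freedom and independent of $\hat\alpha$. Given the mediators, $\hat\beta\sim N\{\beta,\sigma^2(m\hat\Sigma)^{-1}\}$. Therefore
$$(\hat a,\hat b)\overset{d}{=}(a+Z_1,\ b+\varrho Z_2),$$
where $Z_1,Z_2\sim N(0,I_J)$ and $m/\varrho^2\sim\chi^2_{m-J+1}$ are independent.

For $f=a^\top b$ we have $v=|a|^2+|b|^2+J$ and $\kappa\le J^{-1/2}$ everywhere. Since $\varrho\to1$ in probability and $(a+Z_1)^\top Z_2=O_P(v^{1/2})$, Theorem 4 gives $(\hat a^\top\hat b-a^\top b)/v^{1/2}\xrightarrow{d}N(0,1)$.

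The squared denominator of $Z(c)$, multiplied by $qm/\hat\sigma^2$, is $Q_\alpha+Q_\beta-J$, where
$$Q_\alpha=q\hat\alpha^\top\hat\Sigma^{-1}\hat\alpha,\qquad Q_\beta=m\hat\beta^\top\hat\Sigma\hat\beta/\hat\sigma^2.$$
Here $m|\hat a|^2/Q_\alpha\sim\chi^2_{m-J+1}$. Given the mediators, $\hat\sigma^2Q_\beta/\sigma^2$ is non-central $\chi_J^2$, with a non-centrality distributed as $|b|^2\chi_m^2/m$. Hence $Q_\alpha/(|a|^2+J)$, $Q_\beta/(|b|^2+J)$ and $\hat\sigma/\sigma$ tend to one in probability. So does $(Q_\alpha+Q_\beta-J)/v$, which proves (i).

(ii) Let $u$ be the normalized residual of $S$ on $X$, and let $a_0$ be the centre for $a$. Choose the nuisance coefficients so that the stacked data satisfy
$$\mathbf M\Sigma^{-1/2}=ua^\top+\mathbf E,\qquad \mathbf Y/\sigma=m^{-1/2}\mathbf Nb+\mathbf e,\qquad \mathbf N=\mathbf M\Sigma^{-1/2}-ua_0^\top,$$
with standard normal $\mathbf E$ and $\mathbf e$. Then $\|\mathbf N\|_{\rm op}\le n^{1/2}+O_P(J^{1/2})$. So for some $\nu_n\to1$, the matrix $\mathbf L=\mathbf N/(\nu_nm^{1/2})$ has norm at most one with probability tending to one.

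Given $(D_1,D_2)\sim N\{(a,\nu_nb),I_{2J}\}$ and fresh standard normal noise $\mathbf E',\mathbf e'$, generate
$$\mathbf M\Sigma^{-1/2}=uD_1^\top+(I-uu^\top)\mathbf E',\qquad \mathbf Y/\sigma=\mathbf LD_2+(I-\mathbf L\mathbf L^\top)^{1/2}\mathbf e'.$$
On the event $\|\mathbf L\|_{\rm op}\le1$, these data have the correct law. Apply the given test on that event, and accept otherwise.

This defines a test in model (2). Its rejection probability never exceeds that of the given test in the submodel, and the difference is $o_P(1)$. Apply Theorem 4(iii) to the inner product of $a$ and $\nu_nb$. The factor $\nu_n$ multiplies $\delta$ by $1+o(1)$, which changes (4) and (5) by $o(1)$. Attainment follows from (i). ∎

### D. Proof of Theorem 6

Bessel's inequality and (C2.1) give $\sum_l\rho_{il}^2\xi_{il}^2\le C$. Each block therefore has at most $C/\varepsilon^2$ coordinates with $\rho_{il}\ge\varepsilon$. The corresponding $\xi_{il}$ and $W_{il}$ are bounded by $C^{1/2}/\varepsilon^2$. Equations (6)–(8) still hold, the last two by tensorizing the singular value decompositions. We now require admissible polynomials to have maximal influence tending to zero.

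*Step 1: invariance.* Let $\theta'$ be a conditionally independent copy of $\theta$ given $D$, with coordinates $\xi'$. Consider finitely many admissible polynomials, each evaluated at $\xi$, $\xi'$ or $W$. Their joint limit law is unchanged if the blocks are replaced by Gaussian blocks with the same covariances.

This is the invariance principle of Mossel, O'Donnell and Oleszkiewicz (2010). For a smooth test function, Taylor expansion and hypercontractivity bound the effect of replacing block $i$ by $O(\mathrm{Inf}_i^{3/2})$. Here $\mathrm{Inf}_i$ is summed over the tensors involved, and $\sum_i\mathrm{Inf}_i^{3/2}\to0$. The same holds with a conditionally independent copy of $D$ given $\theta$. In particular, $H,\mathsf R,\eta,\zeta$ are defined as before.

*Step 2: Lemma 2.* By Step 1, it suffices to work with Gaussian variables. We check that the proof of Lemma 2 stays within the present class of tensors, which is a closed subspace.

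A singular vector $B=AC/s$ of a matrix formed from $A$, with $\|C\|=1$, vanishes when two indices share a block. It satisfies $\mathrm{Inf}_i(B)\le\mathrm{Inf}_i(A)/s^2$.

In a product or contraction of $B$ and $C$, the entries with a given free index of $B$ in block $i$ have sum of squares at most $\mathrm{Inf}_i(B)\|C\|^2$. The entries with two indices in one block have sum of squares $O\{\sum_i\mathrm{Inf}_i(B)\mathrm{Inf}_i(C)\}\to0$, so they may be deleted. Thus Lemma 2 holds.

*Step 3: a restricted Lemma 3.* Let $g$ be bounded and continuous, and let $h$ be a finite vector of scores. Write $\mathrm E\{g(\eta(h))\mid\zeta\}=\bar g(\zeta(\mathsf Rh))$, where $\bar g$ is a Gaussian convolution of $g$. With $\bar g_n=\bar g\{(Rh_n)(W)\}$,
$$\mathrm E\big|\mathrm E\{g(h_n(\xi))\mid D\}-\bar g_n\big|^2=\mathrm E\big[\{g(h_n(\xi))-\bar g_n\}\{g(h_n(\xi'))-\bar g_n\}\big].$$
By Step 1, this has the same limit as in the Gaussian model, where Lemma 3 makes it zero. The symmetric argument applies to functions of $W$. So Lemma 3 holds when $u$ is a function of $\zeta$ and $w$ is a function of $\eta$.

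In particular, $\mathcal G_D$ and $\eta$ are conditionally independent given $\zeta$. Lemma 5 and the proofs of Theorem 3(i) and (ii) use no more than this.

*Step 4: necessity.* It remains to justify the second equality in (9). The first equality shows that, for small $t$, the variable $w_n=e^{itf_n}$ differs from $\mathrm E_\theta e^{itT_n}/\varphi(t)$ by $o(1)$ in $L^2$. By (8), $w_n$ is within $2\max(\varepsilon,\bar\rho^{1/\varepsilon})+o(1)$ of its own projection on the $\varepsilon$-polynomials.

The influences of that projection are at most $\mathrm E|w_n(\theta)-w_n(\theta^{(i)})|^2$. By (C2.2), they vanish uniformly in $i$. Step 2 shows that $e^{itF}$ is a function of $\eta$. Conditioning the first equality in (9) on $\eta$, and using Step 3, gives the second.

Lemma 4 now applies. Step 3 of the proof of Theorem 2 finishes the argument, with the added requirement that influences are below $1/m$. ∎

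### E. Proofs of the Auxiliary Lemmas

**Proof of Lemma 1.** Some vertex $l$ has two distinct neighbours. Contract $A^l$ with one neighbour $A^{l'}$ along all their common edges. This is a matrix product, with Euclidean norm at most $\|A^l\|_{\rm op}\|A^{l'}\|$. Absorb the other tensors one at a time, using Cauchy–Schwarz. ∎

**Proof of Lemma 2.** Fix $\varepsilon$. Consider bounded sequences of symmetric tensors of order $j$ supported on $\{i:\rho_i\ge\varepsilon\}$. Modulo null sequences, they form a Hilbert space $\mathcal K_j$, the Hilbert ultraproduct, with inner product $\lim j!\langle A_n,B_n\rangle$. The map $A\mapsto[I_j(A;\xi)]$ is an isometry. We show by induction that its range lies in $\mathcal C_j$. This is immediate for diffuse $A$, and hence for $j=1$.

Take $B\in\mathcal K_r$ and $C\in\mathcal K_{j-r}$ with $0<r<j$, and let $B\tilde\otimes C$ be their symmetrized product. By the product formula, $I_j(B\tilde\otimes C)-I_r(B)I_{j-r}(C)$ is admissible of degree at most $j-2$. Hypercontractivity gives $\mathcal C_r\mathcal C_{j-r}\subset\mathcal C_j$. The induction hypothesis thus covers the closed span of all such products.

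Let $A$ be orthogonal to this span. Suppose that for some $r$, the largest singular value $s_n$ of the $d^r\times d^{j-r}$ matrix $A_n$ has a positive limit. The unit singular vectors $B_n=A_nC_n/s_n$ and $C_n=A_n^\top B_n/s_n$ inherit symmetry and support from $A_n$. They satisfy $\langle A_n,B_n\tilde\otimes C_n\rangle=s_n$, which contradicts orthogonality. So $A$ is diffuse. ∎

**Proof of Lemma 3.** Let $u_n$ be uniformly bounded statistics. By (6) and (8), $\mathrm E([u]\mid\mathcal G_\theta)$ is an $L^2$ limit of variables $[p(\xi)]$ with $p$ admissible. By Lemma 2, it is a function of $\eta$. Density gives the first identity, and the second is symmetric. ∎

**Proof of Lemma 4.** We need only $t=t_0/q$ for $q=1,2,\dots$. We may therefore restrict to a separable $\mathsf R$-invariant subspace and regard $\eta$ as a standard normal sequence.

Generate $\zeta$ in two steps. First form $\eta^*=\bar\rho\eta+(1-\bar\rho^2)^{1/2}Z$. Then apply the contraction $\mathsf R/\bar\rho$ and add independent normal noise. It follows that $e^{itF}=\mathrm E\{\tilde w_t(\eta^*)\mid\eta\}$ with $|\tilde w_t|\le2$.

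Fix $m$ and write $\eta=(x,\eta')$ with $x\in\mathbb R^m$. For almost every $\eta'$, the right side is a Gaussian convolution of a bounded function, evaluated at $\bar\rho x$. Hence $x\mapsto e^{it_0F/q}$ agrees almost everywhere with an entire function $\Psi_q$ satisfying
$$|\Psi_q(x+iy)|\le2e^{C|y|^2}.$$
By the identity theorem, $\Psi_1=\Psi_q^q$ for every $q$. A zero of $\Psi_1$ would have infinite order, which is impossible because $|\Psi_1|=1$ on $\mathbb R^m$. So $\Psi_1=e^{iP}$, where $P$ is entire, real on $\mathbb R^m$, and
$$-\operatorname{Im}P(x+iy)\le\log2+C|y|^2.$$
The Borel–Carathéodory inequality on complex lines shows that $P$ has degree at most two. A quadratic part $x^\top Ax$ contributes $2x^\top Ay$ to $\operatorname{Im}P$. This is bounded below in $x$ for every $y$ only if $A=0$. Thus $P$ is affine.

The continuous function $\Psi_qe^{-iP/q}$ takes values in the $q$th roots of unity, so it is constant. For almost every pair of points, the increment of $t_0F-P$ therefore lies in $2\pi q\mathbb Z$ for all $q$, and must be zero. Hence $F$ is affine in $(\eta_1,\dots,\eta_m)$ for almost every $\eta'$.

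The coefficient of $\eta_l$ is $F(\eta+e_l)-F(\eta)$. It is a function of $(\eta_{m+1},\eta_{m+2},\dots)$ for every $m\ge l$, so the zero–one law makes it a constant $a_l$. The bound $|\mathrm Ee^{itF}|\le\exp(-t^2\sum_{l\le m}a_l^2/2)$ shows that $a\in\ell^2$. A second use of the zero–one law gives $F=c+\eta(a)$.

Finally, for every $h\in H$,
$$t_0e^{-t_0^2|a|^2/2}|\langle a,h\rangle|=|\mathrm E\{e^{it_0F}\eta(h)\}|=|\mathrm E\{w_{t_0}\zeta(\mathsf Rh)\}|\le2|\mathsf Rh|.$$
The Riesz representation theorem gives $a=\mathsf R\psi$. ∎

**Proof of Lemma 5.** Take a unit vector $h$ with $\langle\psi,\mathsf Rh\rangle\ne0$. Put $\eta^\perp(x)=\eta(x)-\langle x,h\rangle\eta(h)$ for $x\in H$, and let $\mathcal N=\sigma(\eta^\perp)$. The first property follows from
$$F=c+\eta^\perp(\mathsf R\psi)+\langle\psi,\mathsf Rh\rangle\,\eta(h).$$

The process $e(x)=\zeta(x)-\eta(\mathsf Rx)$ is independent of $\eta$ and has covariance operator $I-\mathsf R^2$. Define
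$$g=(I-\mathsf R^2)^{-1}\mathsf Rh,\qquad \iota=\langle g,\mathsf Rh\rangle,\qquad U=\eta(h)+e(g)/\iota.$$
Given $\eta$, we have $U\sim N\{\eta(h),1/\iota\}$. Moreover,
$$\zeta(x)=\eta^\perp(\mathsf Rx)+\langle x,\mathsf Rh\rangle U+\{e(x)-\langle x,\mathsf Rh\rangle e(g)/\iota\}.$$
The term in braces is uncorrelated with $\eta$ and $e(g)$, so it is independent of $(\eta,U)$. Recall that $\mathcal G_D$ and $\eta$ are conditionally independent given $\zeta$. The law of any $\mathcal G_D$-measurable variable given $(\eta,U)$ therefore depends only on $(\eta^\perp,U)$.

Given $\mathcal N$, observing $U$ is equivalent to observing $N(F,V')$ with
$$V'=\frac{\langle\psi,\mathsf Rh\rangle^2}{\langle(I-\mathsf R^2)^{-1}\mathsf Rh,\mathsf Rh\rangle}.$$
Since $\mathsf R$ has dense range, the direction of $\mathsf Rh$ can approach that of $(I-\mathsf R^2)\psi$. Then $V'\to V$. ∎

**Proof of Lemma 6.** Taylor expansion gives
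$$\partial_Lf_n(\theta')=\sum_{U\supseteq L}\partial_Uf_n(\theta_n)\prod_{i\in U\setminus L}(\theta_i'-\theta_{n,i}).$$
Orthogonality yields (11), and in particular $\mathrm Ev(\theta')\ge v(\theta_n)$.

Let $A$ be a matrix formed by splitting the indices of $\nabla^jf_n(\theta')$. Expand $\mathrm E\,\mathrm{tr}\{(AA^\top)^2\}$ and $\mathrm{Var}\,s_j^2(\theta')$ by Wick's formula. Each is a sum of boundedly many complete contractions of four derivative tensors at $\theta_n$, with bounded diagonal weights. Loops vanish because the tensors vanish on diagonals.

Every graph that occurs is connected. For the trace, it contains a four-cycle. For the variance, it contains two linked pairs and at least one edge between the pairs. By Lemma 1, both quantities are $O\{\kappa(\theta_n)v(\theta_n)^2\}$. Since $\|A\|_{\rm op}^4\le\mathrm{tr}\{(AA^\top)^2\}$, Markov's inequality completes the proof. ∎
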